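\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumitem,fullpage,hyperref}
\newcommand{\p}{\mathbb{P}}
\newcommand{\e}{\mathbb{E}}
\newcommand{\bp}{\mathbf{P}}
\newcommand{\be}{\mathbf{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\den}[1]{\lVert#1\rVert}
\newcommand{\conn}{\leftrightarrow}
\newcommand{\nconn}{\nleftrightarrow}
\newcommand{\1}{\mathbf{1}}
\DeclareMathOperator{\Sep}{Sep}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\dist}{dist}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\title{Existence of a sharp percolation threshold\\ on finite transitive graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Easo characterised the sequences of finite transitive graphs that have a percolation threshold, at which the largest cluster changes from sublinear to linear size. We characterise those that have a \emph{sharp} threshold, at which it changes from logarithmic to linear size. We make no assumption on the degrees. The only new obstruction is a sequence of growing sets $A$ with $O(d\log(2+|A|/d))$ boundary edges, where $d$ is the degree. When there are no such sets, we identify the threshold and the density of the giant cluster. Together with the recent theorem that critical percolation on an infinite transitive graph with $p_c<1$ has no infinite cluster, this proves the conjecture of Alon, Benjamini, and Stacey that the giant cluster is unique at every parameter.
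\end{abstract}

\section{Introduction}

In Bernoulli bond percolation $\p_p^G$, each edge of a graph $G$ is open with probability $p$, independently of the others. The components of the open subgraph are called \emph{clusters}. The theorem of Erd\H{o}s and R\'enyi about the complete graph on $n$ vertices has two parts: a cluster of linear size appears when $p$ crosses $1/n$, and before this all clusters have logarithmic size. Easo \cite{Eas22} determined which sequences of finite transitive graphs share the first feature. We determine which share both.

By a \emph{sequence} $(G_n)$ we always mean a sequence of finite, simple, connected, vertex-transitive graphs whose volumes tend to infinity. We write $N$, $d$ and $D$ for the number of vertices, the degree and the diameter, usually omitting the index $n$. A sequence is \emph{sparse} if $d/N\to0$ and \emph{dense} if $\liminf d/N>0$. A set of vertices $A$ has density $\den A:=|A|/N$ and edge boundary $\partial A$, and $K_A$ is the union of the clusters that meet $A$. We write $K_1$ and $K_2$ for the two largest clusters, $o$ for a fixed vertex, and $B(x,r)$ for a ball. Finally,
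\[
\Sep=\Sep(G):=\min\{|\partial A| : N/3\le |A|\le 2N/3\}.
\]

Parameters $p_n\in[0,1]$ form a \emph{percolation threshold} if, for each $\eps>0$, we have $\den{K_1}\to0$ in probability under $\p_{(1-\eps)p_n}$, while $\p_{(1+\eps)p_n}(\den{K_1}\ge\alpha)\to1$ for some $\alpha>0$. (Parameters above $1$ are read as $1$.) Following \cite{Eas24}, the threshold is \emph{sharp} if for each $\eps>0$ there is also $C<\infty$ such that
\[
\p_{(1-\eps)p_n}\bigl(|K_1|\ge C\log N\bigr)\to0 .
\]
For $m\ge2$, a dense sequence is \emph{$m$-molecular} if each $G_n$ has an automorphism-invariant set of $O(N)$ edges whose removal leaves $m$ components. The main theorem of \cite{Eas22} says that a threshold exists if and only if condition (i) below holds. Sharpness is governed by one further obstruction.

\begin{defn}
A sequence is \emph{pinched} if there are sets $A_n\subseteq V(G_n)$ with $|A_n|\le N/2$ and $|A_n|\to\infty$ such that
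\[
|\partial A_n|=O\bigl(d\log(2+|A_n|/d)\bigr).
\]
\end{defn}

For example, the tori $\mathbb Z_n\times\mathbb Z_{\lceil\log n\rceil}$ are pinched because they are thin. The Cartesian product of the complete graph on $n$ vertices with $\mathbb Z_n^2$ is pinched because few edges leave each clique.

\begin{thm}\label{thm:main}
A sequence has a sharp percolation threshold if and only if both of the following hold.
\begin{enumerate}[nolistsep,label=\textup{(\roman*)}]
\item It contains an $m$-molecular subsequence for at most finitely many integers $m$.
\item It contains no sparse pinched subsequence along which $\Sep\to\infty$.
\end{enumerate}
\end{thm}

The qualifications in (ii) exempt two degenerate families: dense graphs, and graphs such as cycles for which $\Sep$ is bounded. Most of the work goes into the next theorem, which gives the density of the giant cluster at every parameter. Let $\rho(\lambda)$ be the survival probability of a Poisson$(\lambda)$ branching process, with $\rho(\infty):=1$. For an infinite transitive graph $G$, let $\theta_G(p):=\p_p^G(|K_o|=\infty)$.

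\begin{thm}\label{thm:local}
Suppose that $(G_n)$ has no pinched subsequence. Then $\sup_p\p_p^{G_n}(\den{K_2}\ge\alpha)\to0$ for every $\alpha>0$. Moreover, the following limits hold in probability under $\p_{p_n}^{G_n}$.
\begin{enumerate}[nolistsep,label=\textup{(\arabic*)}]
\item If $d\to\infty$ and $dp_n\to\lambda\in[0,\infty]$, then $\den{K_1}\to\rho(\lambda)$.
\item If $G_n$ converges locally to $G$ and $p_n\to p$, then $p_c(G)<1$ and $\den{K_1}\to\theta_G(p)$.
\end{enumerate}
In particular, the threshold is $1/d$ in the first case and $p_c(G)$ in the second.
\end{thm}

When the degrees are bounded, these conditions reduce to conditions on the diameter.

\begin{cor}\label{cor:bounded}
Let $(G_n)$ have bounded degrees.
\begin{enumerate}[nolistsep,label=\textup{(\arabic*)}]
\item If $D=o(N/\log N)$, then $\sup_p\p_p^{G_n}(\den{K_2}\ge\alpha)\to0$ for every $\alpha>0$.
\item The threshold is sharp if and only if there is no subsequence along which $N/D\to\infty$ and $N/D=O(\log N)$.
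\end{enumerate}
\end{cor}

Part (1) is Conjecture 1.1 of Alon, Benjamini, and Stacey \cite{ABS04}. Its supercritical case is due to Easo and Hutchcroft \cite{EH21}.

The closest earlier result on sharpness is Easo's \cite{Eas24}, which builds on the proof of Schramm's locality conjecture \cite{EH23}. It assumes bounded degrees, and it proves sharpness and identifies the threshold unless a subsequence of the rescaled graphs lies within Gromov--Hausdorff distance $e^{(\log D)^{1/9}}/D$ of a circle. It also suggests that exponentially stretched tori should mark the true borderline. Part (2) gives the exact criterion, with the borderline in that place. For growing degrees, the conclusion of Theorem~\ref{thm:local}(1) was obtained in \cite{DEKK23,DK24} for general regular graphs, under hypotheses that include a boundary at least proportional to the volume. Under transitivity, we need only a superlogarithmic boundary.

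Our method also locates the threshold of every sparse sequence up to universal constants, whether or not it is pinched. For comparison, the bounds in \cite[Proposition 5]{Eas22} are $1/(d-1)$ and $2(\log N)/d$.

\begin{prop}\label{prop:location}
There is a universal constant $C$ such that every sparse sequence satisfies
\[
\lim \e_{1-e^{-\beta_*/5}}\den{K_1}=0\quad\text{and}\quad\liminf \e_{1-e^{-C\beta_*}}\den{K_1}\ge\frac12,
\qquad\text{where }\beta_*:=\frac1d+\frac{\log(N/d)}{\Sep}.
\]
\end{prop}

This is a finite counterpart of the bound $p_c\le C/d$ of Hartarsky, Severo, and Teixeira \cite{HST26}; see also \cite{HT21}. We do not obtain a useful bound on the width of the critical window, and for pinched sequences we locate the threshold only up to constants.

\subsection{Background results}\label{sec:background}

Besides the theorem of \cite{Eas22} stated above, we use the following results. Write $\chi:=\e_p|K_o|$. For a finite set $S\ni o$, let
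\[
\varphi_p(S):=p\sum_{xy\in\partial S,\ x\in S}\p_p(o\conn x\text{ in }S).
\]
\begin{enumerate}[label=(R\arabic*),itemsep=0pt]
\item A dense sequence has percolation threshold $1/d$ \cite{BBCR10}.
\item In a finite connected transitive graph, every nonempty proper subset has at least $d$ boundary edges \cite{Mad71}.
\item In a transitive graph, $\varphi_p(S)<1$ implies $\chi\le|S|/(1-\varphi_p(S))$. If the graph is infinite and $p<p_c$, such an $S$ exists \cite{DT16}. Also, $\p_p(|K_o|\ge j)\le2e^{-j/(2\chi^2)}$ for $j>\chi^2$ \cite{AN84}.
\item For an infinite connected transitive graph $G$, we have $p_c<1$ if and only if $G$ has superlinear growth \cite{DGRSY20}. The function $\theta_G$ is continuous on $(p_c,1]$ \cite{Sch99}.
\item If $G$ is an infinite connected transitive graph with $p_c<1$, then $\theta_G(p_c)=0$ \cite[Theorem 1.1]{OAI26}.
\end{enumerate}
The last result is a recent preprint, so we record where it is needed. It enters Theorem~\ref{thm:local}, and hence Corollary~\ref{cor:bounded}(1), only for bounded degrees and parameters converging to $p_c(G)$. It also enters the bounded-degree case of the `only if' direction of Theorem~\ref{thm:main}, and hence that direction of Corollary~\ref{cor:bounded}(2). Nothing else depends on it.

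\subsection{Proof strategy}

Section~\ref{sec:cut} proves an inequality for arbitrary weighted graphs. Suppose that every vertex has a fair chance of connecting to $S\cup T$, and that every set with a large cut to $T$ is very likely to do so. Then, after sprinkling, the probability that $S$ and $T$ are disconnected is exponentially small in the minimum cut between them.

This is inspired by the proof of supercritical sharpness by Diskin, Easo, Radhakrishnan, Sudakov, and Tassion \cite{DERST26}. From them we take the idea of exploring clusters from midpoints between two sets and attaching these clusters by sprinkling. Their argument starts each exploration from a fully open ball, at a cost exponential in the size of the ball. We replace the open balls by a covariance estimate and a maximum principle. The resulting constant does not involve the degree and is polynomial in the remaining parameters.

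This dependence lets us feed the inequality's conclusion back into its hypothesis. In Section~\ref{sec:grow} we do so repeatedly, with summable sprinkling, to make clusters larger and larger, and then we merge them all in one step. The iteration needs a polynomial isoperimetric inequality, which Section~\ref{sec:iso} supplies for all sets whose boundary is much smaller than $\Sep$. Sections~\ref{sec:char} and~\ref{sec:location} deduce the stated results.

\section{The cut lemma}\label{sec:cut}

Consider a finite graph with nonnegative edge weights $w$. Under $\bp_w$, each edge $e$ carries an independent Poisson$(w_e)$ number of points, and it is open if it carries at least one. Taking the union of independent configurations adds their weights. Let $\lambda(A,B)$ be the least total weight of a set of edges separating $A$ from $B$.

Suppose that $A$ and $B$ are disjoint, and that $v$ is obtained from $w$ by multiplying the weight of every edge meeting $B$ by $\delta\in(0,1)$. Then
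\begin{equation}\label{eq:thin}
\bp_v(A\nconn B)\le\bp_w(A\nconn B)^\delta .
\end{equation}
Indeed, let $Z$ be the $w$-weight of the edges joining $B$ to the set of vertices connected to $A$ off $B$. The inequality reads $\be e^{-\delta Z}\le(\be e^{-Z})^\delta$, which is Jensen's inequality. From now on, put
\[
\eps(\delta):=(\delta^4/16)^{1/\delta^2}.
\]

\begin{lem}\label{lem:cut}
Let $\delta\in(0,1)$, let $L\ge1$, and let $S$ and $T$ be disjoint nonempty sets of vertices. Suppose that
\begin{enumerate}[nolistsep,label=\textup{(H\arabic*)}]
\item $\bp_w(x\conn S\cup T)\ge\delta$ for every vertex $x$;
\item $\bp_w(C\nconn S\cup T)\le\eps(\delta)$ for every set $C$ disjoint from $S\cup T$ with $\lambda(C,T)\ge L$.
\end{enumerate}
Let $w'$ equal $2\delta w$ on the edges meeting $S\cup T$ and $(1+3\delta)w$ on the others. Then
\[
\bp_{w'}(S\nconn T)\le\exp\Bigl(-\frac{\delta^5}{48L}\,\lambda(S,T)\Bigr).
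\]
\end{lem}

\begin{proof}
A \emph{state} $\sigma$ is a set $X\supseteq S\cup T$ together with a partition of $X$ into \emph{classes}, such that $S$ and $T$ are contained in two different classes. Let $J(\sigma)$ be the number of other classes. An edge is \emph{free} if it has no endpoint in $X$, and is a \emph{frontier} edge if it has exactly one. Given $\sigma$ and $t\in[0,\delta]$, take four independent configurations:
\[
\begin{array}{ll}
\omega\text{, with weights }w\text{ on free edges;}&\zeta\text{, with weights }\delta w\text{ on free and frontier edges;}\\
\omega'\text{, with weights }\delta w\text{ on free edges;}\quad&\xi\text{, with weights }tw\text{ on all edges.}
\end{array}
\]
Let $F$ be the event that $S$ and $T$ are disconnected in their union after each class is contracted to a point. Let $F_e$ be the event that this remains true when the edge $e$ is declared open. Put $U_\sigma(t):=\bp(F)$. By Russo's formula,
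\[
-U_\sigma'(t)=\Pi:=\sum_e w_e\bp(F\setminus F_e).
\]

Let $u(t):=\max_\sigma2^{-J(\sigma)}U_\sigma(t)$. Considering the state whose only classes are $S$ and $T$ gives $\bp_{w'}(S\nconn T)\le u(\delta)$. The function $u$ is Lipschitz and $u(0)\le1$. So it suffices to fix $t$ and a state $\sigma$ attaining the maximum, write $U:=U_\sigma(t)$, and prove that
\begin{equation}\label{eq:goal}
\Pi\ge\frac{\delta^4}{48L}\,\lambda(S,T)\,U.
\end{equation}

\emph{Choosing midpoints.} For $x\notin X$, let $C_x$ be the $\omega$-cluster of $x$. Say that $x$ is \emph{tied} to a class $Y$ if either $x\in Y$, or $x\notin X$ and a $\zeta$-open edge joins $C_x$ to $Y$. By (H1) and \eqref{eq:thin}, each vertex is tied to some class with probability at least $1-(1-\delta)^\delta\ge\delta^2$. Say that $x$ is \emph{anchored} if it is tied to some class, or if $x\notin X$ and $\lambda(C_x,T)\ge L$. All these events are increasing.

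By the max-flow min-cut theorem, there are simple paths $\gamma$ from $S$ to $T$ and numbers $f_\gamma>0$ such that
\[
\sum_\gamma f_\gamma=\lambda(S,T)\qquad\text{and}\qquad\sum_{\gamma\ni e}f_\gamma\le w_e\quad\text{for every }e.
\]
Let $y_\gamma$ be the first vertex of $\gamma$ that is tied to the class of $S$ with probability less than $\delta^2/2$. Let $x_\gamma$ be its predecessor, and let $e_\gamma$ be the edge between them. Let $M_\gamma$ be the event that $x_\gamma$ is tied to the class of $S$ and $y_\gamma$ is tied to a different class. Harris' inequality gives $\bp(M_\gamma)\ge\delta^4/4$. Let $A_\gamma\supseteq M_\gamma$ be the event that both vertices are anchored, and set $R:=\sum_\gamma f_\gamma\1_{A_\gamma}$.

\emph{A lower bound on $\be[\1_FR]$.} The variable $R$ depends only on $\omega$ and on the restriction of $\zeta$ to frontier edges. Let $H$ be the total number of points in these two configurations. When one point is added, the newly anchored vertices lie in at most two $\omega$-clusters $C$, each with $\lambda(C,T)<L$. The paths meeting such a cluster continue to $T$, so their total weight is less than $L$. Hence $R$ increases by at most $2L$, which means that $2LH-R$ is an increasing function. Since $F$ is decreasing, Harris' inequality gives $\Cov(\1_F,R)\ge2L\Cov(\1_F,H)$. (This device goes back to Newman \cite{New80}.)

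The covariance of $\1_F$ with a Poisson count of mean $v$ on the edge $e$ is $-v\bp(F\setminus F_e)$. So $\Cov(\1_F,H)\ge-\Pi$, and
\begin{equation}\label{eq:lower}
\be[\1_FR]\ge U\sum_\gamma f_\gamma\bp(A_\gamma)-2L\Pi .
\end{equation}

\emph{An upper bound on $\be[\1_FR]$.} Fix $\gamma$. Let $W$ be the union of the $(\omega\cup\omega')$-clusters of those of $x_\gamma,y_\gamma$ that lie outside $X$. Reveal $\omega$ and $\omega'$ on the edges meeting $W$, and reveal $\zeta$ on the edges between $W$ and $X$. This determines $A_\gamma$.

Add $W$ to $X$. Form a single class from $W$, the classes containing $x_\gamma$ or $y_\gamma$, and the classes joined to $W$ by a $\zeta$-open edge. After the old classes are contracted and $e_\gamma$ is opened, this new class is connected. If it contains both $S$ and $T$, then $F_{e_\gamma}$ fails, and we set $r_\gamma:=0$. Otherwise we have a new state $\sigma'$, and we set $r_\gamma:=2^{J(\sigma')-J(\sigma)}$.

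Every revealed open edge lies within the new class. Off the interiors of the classes, the unrevealed variables are exactly those that define $U_{\sigma'}(t)$. So the conditional probability of $F_{e_\gamma}$ is $U_{\sigma'}(t)$, which is at most $r_\gamma U$ by the choice of $\sigma$. Therefore
\begin{equation}\label{eq:upper}
\be[\1_FR]\le\sum_\gamma f_\gamma\bigl(\bp(A_\gamma\cap F_{e_\gamma})+\bp(F\setminus F_{e_\gamma})\bigr)\le U\sum_\gamma f_\gamma\be[\1_{A_\gamma}r_\gamma]+\Pi .
\end{equation}

\emph{Comparing the bounds.} On $M_\gamma$, at least two old classes merge, so $r_\gamma\le1/2$. Also $r_\gamma\le1$ unless the new class contains no old class, in which case $r_\gamma=2$.

Suppose that $A_\gamma$ holds and $r_\gamma=2$. Then $x_\gamma$ is anchored but not tied, so $C:=C_{x_\gamma}$ satisfies $\lambda(C,T)\ge L$. Moreover, $C$ is not connected to $X$ using $\omega\cup\omega'$ on free edges and $\zeta$ on frontier edges. Given $C$, these configurations have weight at least $\delta w$ on edges leaving $C$ or $X$, and at least $w$ on edges meeting neither set. By two applications of \eqref{eq:thin}, followed by (H2), the conditional probability of no connection is at most
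\[
\bp_w(C\nconn X)^{\delta^2}\le\eps(\delta)^{\delta^2}=\delta^4/16 .
\]
Hence $\be[\1_{A_\gamma}(1-r_\gamma)]\ge\delta^4/8-\delta^4/16=\delta^4/16$. Combining this with \eqref{eq:lower} and \eqref{eq:upper} gives $(2L+1)\Pi\ge\delta^4\lambda(S,T)U/16$, which implies \eqref{eq:goal}.
\end{proof}

\section{Growing a giant cluster}\label{sec:grow}

In this section $G$ is a finite connected transitive graph and $\delta\in(0,1/100]$. We write $\bp_\beta=\p_{1-e^{-\beta}}$ for percolation with constant weight $\beta$. For real $x>0$, let
\[
\Phi(x):=\min\{|\partial W| : x\le|W|\le N/2\},\qquad\text{with }\min\emptyset:=\infty .
\]

Our first lemma makes large clusters larger, and at the same time improves the failure probability in its own hypothesis. For a fixed weight $\beta$ and $h>0$, define
\[
\lambda_h(C):=\min_{W\supseteq C}\bigl(\beta|\partial W|+h|W|\bigr).
\]

\begin{lem}\label{lem:step}
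Let $\beta\le\beta'\le2\beta$, let $s,M,L\ge1$ with $2e^{-M}\le\eps(\delta)$, and put $h:=M/s$. Suppose that
\[
\bp_{\beta'}(|K_o|\ge s)\ge2\delta,\qquad\text{and}\qquad\bp_{\beta'}(|K_C|<s)\le e^{-M}\quad\text{whenever }\lambda_h(C)\ge L.
\]
Put $\kappa:=\delta^5/(96L)$ and $\beta'':=(1+3\delta)^2\beta'$. Then for every nonempty set $C$ and every $s'>0$,
\[
\bp_{\beta''}(|K_C|<s')\le\min\bigl\{\bp_{\beta'}(|K_C|<s),\,e^{M-\kappa\lambda_h(C)}\bigr\}+\exp\Bigl(\frac{Ms'}{s}-\kappa\min\Bigl\{\beta\Phi(s),\frac N{2s}\Bigr\}\Bigr).
\]
\end{lem}

\begin{proof}
Give the edges of $G$ weight $\beta'$, and join a new vertex $\star$ to every vertex by an edge of weight $h$. Then $\lambda_h(C)\le\lambda(C,\star)\le2\lambda_h(C)$, and
\[
\bp(C\nconn\star)=\be_{\beta'}e^{-h|K_C|}.
\]
This is at most $1-2\delta(1-e^{-M})\le1-\delta$ for a singleton, and at most $2e^{-M}$ when $\lambda_h(C)\ge L$. So Lemma~\ref{lem:cut} applies to $T=\{\star\}$ and any nonempty $S\subseteq V(G)$, with $2L$ in place of $L$.

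Consider percolation on $G$ with weight at least $2\delta\beta'$ on $\partial S$ and at least $(1+3\delta)\beta'$ on the edges not meeting $S$. The lemma gives $\be e^{-h|K_S|}\le e^{-\kappa\lambda_h(S)}$. By Markov's inequality,
\begin{equation}\label{eq:markov}
\bp(|K_S|<x)\le e^{hx-\kappa\lambda_h(S)}\qquad\text{for all }x>0.
\end{equation}

Taking $S=C$ and $x=s$ shows that the first term in the claimed inequality bounds $\bp_{(1+3\delta)\beta'}(|K_C|<s)$. Now reveal $S:=K_C$ at weight $(1+3\delta)\beta'$, and then sprinkle to reach weight $\beta''$. Given $S$, its boundary edges have weight at least $3\delta\beta'$, and the edges not meeting $S$ have weight $\beta''$. So \eqref{eq:markov} applies with $x=s'$. If $|S|\ge s$, then $\lambda_h(S)\ge\min\{\beta\Phi(s),hN/2\}$, which gives the second term.
\end{proof}

Our second lemma merges large clusters into a giant. Its domination argument is in the spirit of Vanneuville's coupling \cite{Van22}. We also need two results about multigraphs.
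\begin{itemize}[itemsep=0pt]
\item If all degrees are even, then the edges at any vertex $v$ can be paired so that replacing each pair $xv,vy$ by an edge $xy$ preserves the edge-connectivity between any two vertices other than $v$ \cite{Lov76}. This is called \emph{splitting off} $v$.
\item For each integer $i\ge1$, a connected multigraph on $r$ vertices has at most $r^{2i}$ cuts of size at most $i$ times the minimum \cite{KS96}.
\end{itemize}

\begin{lem}\label{lem:merge}
For all $\delta$ and $L\ge1$ there is $R\ge1$ with the following property. Let $\beta\ge1/(2d)$, $s,k>0$ and $\ell\ge\max\{1,\log(N/k)\}$ satisfy $s\ge Rk\ell$ and $\beta\Phi(k)\ge R\ell$. Suppose that
\[
\theta:=\bp_\beta(|K_o|\ge s)\ge2\delta,\qquad\text{and}\qquad\bp_\beta(|K_C|<s)\le\eps(\delta)/2\quad\text{whenever }\beta d|C|\ge L.
\]
Then $\be_{(1+8\delta)\beta}\den{K_1}\ge\theta-\delta$.
\end{lem}

\begin{proof}
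Put $\beta_1:=(1+6\delta)\beta$ and $h:=\delta/k$. Sample $\omega\sim\bp_{\beta_1}$, and independently mark each vertex with probability $1-e^{-h}$. Let $X$ be the union of the clusters that have at least $k$ vertices and contain a mark. For large $R$,
\[
\be\den X\ge\theta(1-e^{-hs})\ge\theta-\delta/2 .
\]
So it suffices to show that, after an independent sprinkling of weight $2\delta\beta$, the set $X$ lies in a single cluster with probability at least $1-\delta/2$.

Let $Y_A$ count the vertices of $A$ in clusters of size at least $k$. Opening an edge increases $Y_A$ by at most $2k$. Suppose that we tilt $\bp_{\beta_1}$ by $e^{-uY_A}$, where $0\le u\le h$. Then the odds that an edge is open, given all the other edges, are at least
\[
e^{-2\delta}(e^{\beta_1}-1)\ge e^{(1+3\delta)\beta}-1 .
\]
So the tilted measure dominates $\bp_{(1+3\delta)\beta}$. The same holds on any subgraph of $G$.

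This has two consequences. First, given $X$ and the edges meeting it, the configuration on $G-X$ is percolation tilted by $e^{-hY_{V\setminus X}}$, so it dominates $\bp_{(1+3\delta)\beta}$. Second, $-\frac{d}{du}\log\be_{\beta_1}e^{-uY_A}\ge\theta|A|$ for $u\le h$, so
\[
\bp(X\cap A=\emptyset)\le\be_{\beta_1}e^{-hY_A}\le e^{-2\delta h|A|}\qquad\text{for every set }A.
\]

Let $j:=\lceil2L\rceil$, and let $\omega'\sim\bp_\beta$ be independent of everything else. The probability that some $\omega'$-cluster of size at least $s/j$ misses $X$ is at most
\[
\frac{jN}{s}e^{-2\delta hs/j}\le je^{\ell-2\delta^2R\ell/j}.
\]
Call $X$ \emph{good} if the conditional probability of this event given $X$ is at most $\eps(\delta)/2$. For large $R$, the set $X$ is good with probability at least $1-\delta/4$.

Fix a good $X$. Then $\bp_\beta(x\conn X)\ge2\delta-\eps(\delta)/2\ge\delta$ for every $x$. Any set $C$ with $\beta d|C|\ge L$ has a subset of at most $j$ vertices with the same property. So $C$ meets an $\omega'$-cluster of size at least $s/j$ with probability at least $1-\eps(\delta)/2$, and hence $\bp_\beta(C\nconn X)\le\eps(\delta)$. Since $\lambda(C,T)\le\beta d|C|$, hypotheses (H1) and (H2) hold for every partition of $X$ into $S$ and $T$.

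Let $X_1,\dots,X_r$ be the $\omega$-clusters in $X$. We have $r\le e^\ell$, and we may assume that $r\ge2$. For a bipartition $I$ of these clusters, let $\mu(I)\ge\Phi(k)$ be the least number of edges of $G$ separating its two sides. By Lemma~\ref{lem:cut}, the two sides remain disconnected after sprinkling with conditional probability at most $e^{-\kappa\beta\mu(I)}$, where $\kappa:=\delta^5/(48L)$.

To count bipartitions, contract each $X_i$, double every edge, and split off all the vertices outside $X$. This gives a multigraph on $r$ vertices with edge-connectivity at least $2\Phi(k)$, in which the cut $I$ has at most $2\mu(I)$ edges. So at most $r^{2i}$ bipartitions have $\mu(I)\le i\Phi(k)$. By a union bound, $X$ fails to lie in a single cluster with conditional probability at most
\[
\sum_{i\ge1}r^{2(i+1)}e^{-\kappa\beta i\Phi(k)}\le\sum_{i\ge1}e^{(4-\kappa R)i\ell},
\]
which is at most $\delta/4$ for large $R$.
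\end{proof}

We now iterate the first lemma until the second one applies.

\begin{prop}\label{prop:grow}
For every $\delta\in(0,1/100]$ there is $\eps\in(0,\delta)$ such that, for every $L\ge1$, there is $\Lambda<\infty$ with the following property. Let $\beta\ge1/(2d)$ and $s\ge1$, and put $k:=s/\Lambda$ and $\ell:=\log(N/k)$. Suppose that
\begin{enumerate}[nolistsep,label=\textup{(\alph*)}]
\item $\bp_\beta(|K_C|<s)\le\eps$ whenever $\beta d|C|\ge L$;
\item $\beta\Phi(x)\ge\Lambda\min\{(x/k)^{1/10},\ell\}$ for all $x\ge k$.
\end{enumerate}
Then $\be_{(1+30\delta)\beta}\den{K_1}\ge\bp_\beta(|K_o|\ge s)-3\delta$.
\end{prop}

\begin{proof}
We may assume that $\theta:=\bp_\beta(|K_o|\ge s)\ge3\delta$. In particular $s\le N$, so $\ell\ge\log\Lambda$.

Let $\delta_i:=2^{-i}\delta$. Since $\log(1/\eps(\delta_i))=O(4^i(i+1))$, we can choose $M\ge1$ such that $M_i:=8^iM$ satisfies $4e^{-M_i}\le\eps(\delta_i)$ for all $i\ge0$. Put $\eps:=e^{-M}$. Starting from $\beta_0:=\beta$ and $L_0:=3ML$, define
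\[
s_i:=8^{i^3}s,\quad h_i:=\frac{M_i}{s_i},\quad\beta_{i+1}:=(1+3\delta_i)^2\beta_i,\quad\kappa_i:=\frac{\delta_i^5}{96L_i},\quad L_{i+1}:=\frac{2M_{i+1}}{\kappa_i}.
\]
Then $h_i$ is nonincreasing, $\beta_i\le e^{12\delta}\beta\le2\beta$, and $\log(1/\kappa_i)=O((i+1)^2)$. Here the implicit constants depend only on $\delta$ and $L$.

Let $R$ be the constant of Lemma~\ref{lem:merge} for $\delta$ and $2L$, and let $n\ge0$ be least such that $s_n\ge Rk\ell^{11}$. For $i<n$ we have $\ell\ge(\Lambda8^{i^3}/R)^{1/11}$. If $\Lambda$ is large, we also have $N/(2s_i)\ge e^\ell/(2R\ell^{11})\ge\ell$. Together with (b), this shows that for $i<n$,
\begin{equation}\label{eq:room}
\min\Bigl\{\beta\Phi(s_i),\frac N{2s_i}\Bigr\}\ge\Bigl(\frac{\Lambda8^{i^3}}R\Bigr)^{1/11}\ge\frac1{\kappa_i}\Bigl(\frac{M_is_{i+1}}{s_i}+M_{i+1}+1\Bigr).
\end{equation}
The last inequality holds for large $\Lambda$ because its right side is $e^{O((i+1)^2)}$.

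We claim that for all $i\le n$,
\begin{align}
\bp_{\beta_i}(|K_C|<s_i)&\le e^{-M_i}&&\text{whenever }\lambda_{h_i}(C)\ge L_i,\label{eq:I1}\\
\bp_{\beta_i}(|K_C|<s_i)&\le\bp_\beta(|K_C|<s)+\textstyle\sum_{j=1}^ie^{-M_j}&&\text{for every }C\neq\emptyset.\label{eq:I2}
\end{align}
For $i=0$, this follows from (a), since $\lambda_{h_0}(C)\le(\beta d+M)|C|\le3M\beta d|C|$.

Suppose that the claim holds for some $i<n$. Since $\sum_{j\ge1}e^{-M_j}\le\eps<\delta$, inequality \eqref{eq:I2} gives $\bp_{\beta_i}(|K_o|\ge s_i)\ge2\delta$. So Lemma~\ref{lem:step} applies with $\delta_i,\beta_i,s_i,M_i,L_i$ and $s'=s_{i+1}$. By \eqref{eq:room}, the second term in its conclusion is at most $e^{-M_{i+1}}/2$. This proves \eqref{eq:I2} for $i+1$. If $\lambda_{h_{i+1}}(C)\ge L_{i+1}$, then also $\lambda_{h_i}(C)\ge L_{i+1}$. In that case the first term is at most $e^{M_i-2M_{i+1}}\le e^{-M_{i+1}}/2$, which proves \eqref{eq:I1} for $i+1$.

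Finally, we apply Lemma~\ref{lem:merge} with $\beta_n$, $s_n$, $k\ell^{10}$ and $2L$ in place of $\beta$, $s$, $k$ and $L$. We have $s_n\ge Rk\ell^{11}$ by the choice of $n$, and (b) gives $\beta_n\Phi(k\ell^{10})\ge\Lambda\ell\ge R\ell$. The other two hypotheses follow from \eqref{eq:I2} and (a), since $2\eps\le\eps(\delta)/2$. The result follows because $(1+8\delta)e^{12\delta}\le1+30\delta$.
\end{proof}

\section{Isoperimetry and bottlenecks}\label{sec:iso}

The arguments in this section average a set over the automorphism group, as in \cite{BS92}. Fix a nonempty set $A$ with $a:=|A|\le N/2$ and $b:=|\partial A|$. Let $g$ be a uniformly random automorphism, and define
\[
\varrho(x,y):=\p(y\notin gA\mid x\in gA).
\]
This is an automorphism-invariant pseudometric with values in $[0,1]$. Double counting gives
\begin{equation}\label{eq:rho}
\sum_{y\sim x}\varrho(x,y)=\frac ba\qquad\text{and}\qquad\sum_y(1-\varrho(x,y))=a .
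\end{equation}
So $\varrho(x,y)\le(b/a)\dist(x,y)$, at most $2a$ vertices $y$ have $\varrho(o,y)\le1/2$, and some vertex has $\varrho(o,y)\ge1/2$. In particular $D\ge a/(2b)$. We also record that
\begin{equation}\label{eq:sep}
\frac N{6D}\le\Sep\le\frac{Nb}{a}.
\end{equation}
The first inequality is $D\ge a/(2b)$ applied to a set attaining $\Sep$. For the second, take a union of translates of $A$, adding them one at a time until at least $N/3$ vertices are covered. Each new translate can be chosen to add at least $2a/3$ vertices, so at most $N/a$ translates are used.

The next lemma uses the four-ball packing argument of Benjamini, Finucane, and Tessera \cite{BFT17}.

\begin{lem}\label{lem:iso}
There is a universal constant $c>0$ such that every nonempty set $A$ with $|A|\le N/2$ satisfies
\[
|\partial A|\ge c\min\bigl\{d(|A|/d)^{1/5},\ \Sep\bigr\}.
\]
\end{lem}

\begin{proof}
Suppose that $b\le cd(a/d)^{1/5}$, where $c$ is small. We will show that $\Sep=O(b)$. By \eqref{eq:sep}, we may assume that $a\le N/20$. Put $r:=a/(4b)$, so that $r\ge(a/d)^{4/5}/(4c)$ and $D\ge2r$. By (R2) we have $a/d\ge c^{-5}$, so $r$ is large.

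Let $W_u:=\{x:\varrho(o,x)\le u\}$. By \eqref{eq:rho},
\[
\int_{1/4}^{1/2}|\partial W_u|\,du\le\sum_{x\in W_{1/2}}\sum_{y\sim x}\varrho(x,y)\le2b .
\]
So there is a set $W\supseteq B(o,r)$ with $|W|\le2a$ and $|\partial W|\le8b$.

There is an integer $1\le q\le r/300$ such that $|B(o,3q+1)|<4|B(o,q)|$. Otherwise, since $\log_34>5/4$, we would have $2a\ge|B(o,r)|\ge c'dr^{5/4}\ge c'(4c)^{-5/4}a$ for a universal $c'>0$, which is false for small $c$. Put $l:=2q+1\le r/100$, and fix a geodesic $\gamma_0,\dots,\gamma_D$.

Suppose that $\gamma_i$ is a closest point of $\gamma$ to a vertex $z$, and that $l\le i\le D-l$. We claim that $\dist(z,\gamma_i)<l$. If not, let $z'$ be the vertex at distance $l$ from $\gamma_i$ on a geodesic to $z$. The balls of radius $q$ around $\gamma_{i-l},\gamma_i,\gamma_{i+l},z'$ are then disjoint subsets of $B(\gamma_i,3q+1)$, contrary to the choice of $q$.

For $l\le j\le D-l$, let $U_j:=\bigcup_{i=l}^jB(\gamma_i,l)$. Consider an edge from $B(\gamma_i,l)\subseteq U_j$ to a vertex $z\notin U_j$. The closest point of $\gamma$ to $z$ has index within $2l+2$ of $i$. By the claim, this index lies outside $[l,j]$. Hence
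\begin{equation}\label{eq:ends}
\text{every edge of $\partial U_j$ lies inside $B(\gamma_l,3l+3)$ or inside $B(\gamma_j,3l+3)$.}
\end{equation}

Let $t:=\lfloor D/6\rfloor$. By \eqref{eq:ends}, the set $U_{D-l}$ contains $B(\gamma_{\lfloor D/2\rfloor},2t)$. It is also covered by $8$ balls of radius $t$. By transitivity and induction, every ball of radius $it$ is covered by $8^{i-1}$ balls of radius $t$. Since $D\le7t$, we get $|U_{D-l}|\ge|B(o,t)|\ge8^{-6}N$.

Take the least $j$ with $|U_j|\ge8^{-6}N$. Add to $U_j$ two translates of $W$, containing $B(\gamma_l,r)$ and $B(\gamma_j,r)$ respectively. The resulting set has at least $8^{-6}N$ vertices and at most $8^{-6}N+6a\le N/2$. By \eqref{eq:ends}, it has at most $16b$ boundary edges. Applying \eqref{eq:sep} to this set completes the proof.
\end{proof}

To show that a small boundary prevents a giant cluster, we use a variance bound. Let $f$ be a nonnegative linear combination of indicators of increasing events, each of which is witnessed by at most $k$ open edges whenever it occurs. Suppose that changing one edge changes $f$ by at most $\Delta$. Then
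\begin{equation}\label{eq:var}
\Var f\le k\Delta\,\e_pf .
\end{equation}
This follows from the Efron--Stein inequality, because each event has at most $k$ open pivotal edges when it occurs, and none otherwise. For example, the number $Y_k$ of vertices in clusters of size at least $k$ satisfies $\Var Y_k\le2k^2\e_pY_k$.

\begin{lem}\label{lem:pinch}
Let $k\ge2$ be an integer. Call an edge \emph{bad} if it is open and its cluster has at least $k$ vertices. Suppose that each edge is bad with probability at most $\pi<1$. Then for every nonempty set $A$ with $a=|A|\le N/2$ and $b=|\partial A|$,
\[
(\e_p\den{K_1})^2\le\e_p\den{K_o}\le\frac kN+8\Bigl(\frac{k^3b}{a(1-\pi)^{2b}}\Bigr)^{1/2}.
\]
\end{lem}

\begin{proof}
The first inequality follows from transitivity. Let $\eta$ be the square root in the statement. We may assume that $\eta<1/8$, so that $b/a\le\eta$.

Along a path from $o$ to a vertex with $\varrho(o,\cdot)\ge1/2$, the function $\varrho(o,\cdot)$ moves in steps of at most $\eta$. So there are at least $1/(6\eta)$ vertices at pairwise $\varrho$-distance at least $2\eta$. By transitivity, the set $\{z:\varrho(o,z)<\eta\}$ has density at most $6\eta$.

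Now fix $z$ with $\varrho(o,z)\ge\eta$, and condition the automorphism $g$ on the event $\{o\in gA,\ z\notin gA\}$. This event has probability at least $\eta a/N$. So by \eqref{eq:rho}, each edge belongs to $\partial(gA)$ with conditional probability at most $2b/(\eta a)$. Let $Z(\omega)$ be the conditional probability, over $g$, that $\partial(gA)$ contains no bad edge.

Harris' inequality gives $\e_pZ\ge(1-\pi)^b$. Opening an edge creates at most $k^2$ bad edges, so \eqref{eq:var} applied to $1-Z$ gives $\Var Z\le2k^3b/(\eta a)$. If $o\conn z$ and $|K_o|\ge k$, then $Z=0$. By Chebyshev's inequality, this has probability at most $2\eta$. Summing over $z$ gives the result.
\end{proof}

\section{Characterising the existence of a sharp threshold}\label{sec:char}

We will use two standard comparisons with branching processes. The exploration of $K_C$ is dominated by a process with $|C|$ ancestors and $\operatorname{Bin}(d,p)$ offspring. For $a\in(0,1)$, until it has found $ad$ vertices, it dominates a process with $\operatorname{Bin}(\lceil(1-a)d\rceil,p)$ offspring.

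We also note that if $G_n$ converges locally to $G$, then
\begin{equation}\label{eq:pc}
\Sep\to\infty\implies p_c(G)<1,\qquad\qquad\Sep=O(1)\implies p_c(G)=1 .
\end{equation}
In the first case, Lemma~\ref{lem:iso} gives $|\partial A|\ge c|A|^{1/5}$ for all finite sets in $G$, so $G$ has superlinear growth. In the second, $N/D$ is bounded by \eqref{eq:sep}. Packing balls along a geodesic then gives $|B(o,r)|\le(2r+1)N/D=O(r)$. Both implications now follow from (R4).

\begin{proof}[Proof of Theorem~\ref{thm:local}]
Since no subsequence is pinched,
\begin{equation}\label{eq:big}
\frac{\Sep}{d\log(2+N/d)}\to\infty .
\end{equation}
In particular $p_c(G)<1$ in case (2), by \eqref{eq:pc}. Every subsequence of $(G_n,p_n)$ has a further subsequence as in case (1) or (2). So it suffices to show in these two cases that $\den{K_1}\to\theta$ and $\den{K_2}\to0$ in probability, where $\theta$ is the claimed limit.

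For each fixed $k$, we have $|K_1|+|K_2|\le Y_k+2k$ and $\Var(Y_k/N)\to0$. Also $\lim_{k\to\infty}\limsup_n\e Y_k/N\le\theta$, by the branching process comparison or by local convergence. So $\den{K_1}+\den{K_2}\le\theta+o(1)$ with high probability, and it remains to prove that
\[
\liminf\e_{p_n}\den{K_1}\ge\theta .
\]
We may assume that $\theta>0$. This means that $\lambda>1$ in case (1) and, by (R5), that $p>p_c(G)$ in case (2). We will apply Proposition~\ref{prop:grow}, and we begin by checking its hypothesis (a).

In case (1), fix $\lambda'\in(1,\lambda)$ and put $\beta:=\lambda'/d$. Take $\delta$ so small that $(1+30\delta)\lambda'<\lambda$. Choose $a>0$ with $(1-a)\lambda'>1$, and put $s:=ad$ and $\theta':=\rho((1-a)\lambda')$. The branching process comparison gives
\[
\bp_\beta(|K_C|<s)\le(1-\theta'+o(1))^{|C|}
\]
uniformly in $C$. So (a) holds for some constant $L$ and all large $n$, and $\bp_\beta(|K_o|\ge s)\ge\theta'-o(1)$.

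In case (2), fix $p'=1-e^{-\beta}\in(p_c(G),p)$ and put $\theta':=\theta_G(p')$. Take $\delta$ so small that $1-e^{-(1+30\delta)\beta}<p$. Choose an integer $u$ with $(1-\theta')^u\le\eps/2$, and then $j$ with $\p^G_{p'}(j\le|K_o|<\infty)\le\eps/(2u)$. Any set $C$ of at least $ud^{2j+1}$ vertices contains $u$ vertices at pairwise distance more than $2j$. The events that their clusters have size at least $j$ are independent. Hence, for every fixed $s\ge j$ and all large $n$,
\[
\bp_\beta(|K_C|<s)\le(1-\theta')^u+u\,\bp_\beta(j\le|K_o|<s)\le\eps .
\]
So (a) holds with a constant $L$ that does not depend on $s$, and $\bp_\beta(|K_o|\ge s)\ge\theta'$. We take $s$ to be a large constant, chosen after $\Lambda$.

We now check (b). In both cases $\beta d\ge1$, and the ratio $k/d$ is eventually constant. If $k\le|W|\le N/2$, then Lemma~\ref{lem:iso} gives
\[
\beta|\partial W|\ge c\min\bigl\{(k/d)^{1/5}(|W|/k)^{1/5},\ \Sep/d\bigr\}.
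\]
If the minimum is the second term, then $\beta|\partial W|\ge\Lambda\ell$ for large $n$, by \eqref{eq:big}. Suppose that it is the first term. In case (2), we obtain (b) by taking $s$ large. In case (1), we have $k\to\infty$, so $\beta\Phi(k)\to\infty$ because no subsequence is pinched. Taking the geometric mean of the first term and the bound $\beta|\partial W|\ge\beta\Phi(k)$ gives $\beta|\partial W|\ge\Lambda(|W|/k)^{1/10}$ for large $n$.

Proposition~\ref{prop:grow} now gives $\liminf\e_{p_n}\den{K_1}\ge\theta'-3\delta$. We can make $\delta$ arbitrarily small. By the continuity of $\rho$ and by (R4), we can also make $\theta'$ arbitrarily close to $\theta$.
\end{proof}

\begin{proof}[Proof of the `if' direction of Theorem~\ref{thm:main}]
By (i) and \cite{Eas22}, there is a threshold $(p_n)$. Fix $\eps\in(0,1)$. By the tail bound in (R3) and a union bound, it suffices to show that $\chi$ is bounded at $(1-\eps)p_n$. For this, it is enough that every subsequence has a further subsequence along which $\chi$ is bounded.

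By (ii), we can pass to a subsequence that is dense, or has bounded $\Sep$, or has no pinched subsequence. We can further assume that either $d\to\infty$ or $G_n$ converges locally to a graph $G$.

Suppose that $d\to\infty$. Then $\Sep$ is unbounded by (R2), so (R1) or Theorem~\ref{thm:local} gives $dp_n\to1$. Hence $\chi$ is bounded, by comparison with a subcritical branching process.

Suppose instead that $G_n\to G$. Then $\limsup p_n\le p_c(G)$, by Theorem~\ref{thm:local} or by \eqref{eq:pc}. Put $p:=(1-\eps/2)p_c(G)$. By (R3), there is a finite set $S$ in $G$ with $\varphi_p(S)<1$. A copy of $S$ satisfies the same inequality in $G_n$ for large $n$, so $\chi$ is again bounded.
\end{proof}

For the converse, suppose that either $d\to\infty$, or $G_n$ converges locally to a graph $G$ with $p_c(G)<1$. Put $q_n:=1/d$ in the first case and $q_n:=p_c(G)$ in the second. The next two lemmas show that clusters become superlogarithmic at $q_n$, but that on a pinched sequence the giant appears only later.

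\begin{lem}\label{lem:superlog}
For all $\eps>0$ and $C<\infty$, we have $\p_{(1+\eps)q_n}(|K_1|\ge C\log N)\to1$.
\end{lem}

\begin{proof}
Put $p:=(1+\eps)q_n\ge1/d$. By monotonicity, we may assume that $p<1$. We first find positive integers $r=r_n$ and $k=k_n$ such that
\[
\frac k{r\log d}\to\infty\qquad\text{and}\qquad\liminf\p_p\bigl(|K_o\cap B(o,r)|\ge k\bigr)>0 .
\]
If $d\to\infty$, the branching process comparison and the second moment method allow $k$ of order $d$ and $r$ of order $\log d$.

If $G_n\to G$, explore the cluster of $o$ in $G$ breadth first. Whenever a generation has at most $u$ vertices, the exploration stops with conditional probability at least $(1-p)^{du}$. So the generation sizes tend to infinity almost surely when the cluster is infinite. Hence, for each $u$, there is $r$ such that the first $r$ generations contain at least $ur$ vertices with probability at least $\theta_G(p)/2$. A diagonal argument gives $r_n$ and $k_n$.

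Let $j:=\lceil C\log N\rceil$. We claim that $\p_p(|K_o|\ge j)\ge N^{-o(1)}$. This is clear if $k\ge j$. Otherwise, place $\lceil j/k\rceil$ vertices along a geodesic from $o$, at spacing $2r+1$. This takes length $O(jr/k)=o(\log N/\log d)$, which is less than $D$. Ask that this part of the geodesic be open, and that each chosen vertex be connected to at least $k$ vertices of its ball of radius $r$. These balls are disjoint, so $|K_o|\ge j$ on this event. By Harris' inequality, the event has probability at least $\exp(-O(jrk^{-1}\log d))=N^{-o(1)}$.

Finally, \eqref{eq:var} gives $\p_p(Y_j=0)\le2j^2/\e_pY_j\to0$.
\end{proof}

\begin{lem}\label{lem:nogiant}
If the sequence is also sparse and pinched, then there is $\eps>0$ such that $\e_{(1+\eps)q_n}\den{K_1}\to0$ along a subsequence.
\end{lem}

\begin{proof}
Let $A=A_n$ be the sets in the definition of a pinched sequence, with $a=|A|$ and $b=|\partial A|$. Pass to a subsequence along which $a/d$ either is bounded or tends to infinity. Put $p:=(1+\eps)q_n$, where $\eps\le1$ is small enough that $p<1$. There is a constant $C$, independent of $\eps$, such that $pb\le C\log(2+a/d)$.

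Given $\eta>0$, we can choose $\eps$ and $k\ge2$ such that $\p_p(|K_o|\ge k/2)\le\eta$ for all large $n$. If $d\to\infty$, this follows from the branching process comparison. If $G_n\to G$, it follows from (R5) and the fact that this probability is eventually a fixed polynomial in $p$.

Suppose that $a/d$ is bounded, so that $pb$ is bounded. For each vertex $x$, we have $\sum_{v\in A}\p_p(v\conn x)\le\eta a+k$. Averaging over the choice of root $o\in A$, we find a root for which $\varphi_p(A)\le pb(\eta+k/a)$. This is at most $1/2$ for small $\eta$ and large $n$. By (R3), $\chi\le2a=O(d)=o(N)$, which suffices.

Suppose instead that $a/d\to\infty$. An edge is bad only if it is open and, after it is deleted, one of its endpoints has a cluster of size at least $k/2$. So Lemma~\ref{lem:pinch} applies with $\pi=2p\eta$. For $\eta\le1/4$,
\[
\frac b{a(1-\pi)^{2b}}=O\Bigl(\frac{\log(2+a/d)}{a/d}\,(2+a/d)^{8C\eta}\Bigr).
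\]
This tends to zero if $8C\eta<1$.
\end{proof}

\begin{proof}[Proof of the `only if' direction of Theorem~\ref{thm:main}]
Let $(p_n)$ be a sharp threshold. Then (i) holds by \cite{Eas22}. If (ii) fails, pass to a sparse pinched subsequence with $\Sep\to\infty$, along which either $d\to\infty$ or $G_n\to G$. In the latter case, $p_c(G)<1$ by \eqref{eq:pc}. Sharpness and Lemma~\ref{lem:superlog} give $\limsup p_n/q_n\le1$. So for every $\eps>0$ there is a giant cluster with high probability at $(1+\eps)q_n$, which contradicts Lemma~\ref{lem:nogiant}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:bounded}]
If $D=o(N/\log N)$, then $\Sep/\log N\to\infty$ by \eqref{eq:sep}. By Lemma~\ref{lem:iso}, no subsequence is pinched. So part (1) follows from Theorem~\ref{thm:local}.

Suppose instead that $N/D=O(\log N)$. By the pigeonhole principle, there is $r\in[D/4,D/2)$ such that $B(o,r)$ has $O(N/D)$ boundary edges. This ball has between $D/4$ and $N/2$ vertices, so the sequence is pinched. If $N/D$ is bounded, then applying \eqref{eq:sep} to the same ball shows that $\Sep$ is bounded. Conversely, $N/D\to\infty$ implies $\Sep\to\infty$, again by \eqref{eq:sep}.

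So (ii) fails exactly when there is a subsequence as in part (2). Condition (i) is automatic for bounded degrees, and Theorem~\ref{thm:main} completes the proof.
\end{proof}

\section{Bounding the threshold location}\label{sec:location}

\begin{proof}[Proof of Proposition~\ref{prop:location}]
Put $m:=N/d$, which tends to infinity. We first work at weight $\beta_*/5$. If $\Sep\ge d\log m$, then the parameter is at most $2/(5d)$, so $\chi\le2$. Otherwise, apply Lemma~\ref{lem:pinch} to a set attaining $\Sep$, with $k=2$ and $\pi=1-e^{-\beta_*/5}$. We have $b/a\le3(\log m)/m$ and $(1-\pi)^{-2b}\le m^{4/5}$. In either case, $\e\den{K_1}\to0$.

For the second assertion, we apply Proposition~\ref{prop:grow} with $\delta=1/100$, $L=1$, $s=d/2$ and $\beta=C_0\beta_*$. Thus $\eps$ and $\Lambda$ are universal constants. Since $\beta d\ge C_0$, the branching process comparison gives $\bp_\beta(|K_o|<d/2)\le\eps$ when $C_0$ is large. (This is trivial if $d=2$.) Hence (a) holds.

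Lemma~\ref{lem:iso} gives
\[
\beta\Phi(x)\ge cC_0\min\{(x/d)^{1/5},\log m\}.
\]
Since $k=d/(2\Lambda)$ and $\ell=\log(2\Lambda m)$, this implies (b) for a large universal $C_0$ and all large $n$. We conclude that $\be_{2\beta}\den{K_1}\ge1-\eps-3\delta\ge1/2$, so we may take $C=2C_0$.
\end{proof}

\end{document}
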